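\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{d-1}}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\lo}{U^{\rm lo}}
\newcommand{\hi}{U^{\rm hi}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\re}{Re}

\title{Global classical solutions to 2D and 3D irrotational compressible Euler equations of Chaplygin gases with small $H^s$ initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Majda's conjecture on Chaplygin gases for all small irrotational data. Let $d\in\{2,3\}$ and $s>d/2+1$. Every small irrotational $H^s(\R^d)$ perturbation of a gas at rest generates a global classical solution, whose $H^s$ norm stays comparable to its initial value. No spatial weight, angular regularity or symmetry is assumed. For $d=3$, Gao and Yin had obtained global existence in $H^N$, $N\ge15$, with a weight $\w x^{1+\mu}$ on thirteen derivatives and with a growing bound on the $H^N$ norm. We also prove global existence and scattering for the relativistic membrane equation in the same unweighted spaces. The proof replaces time decay by global bilinear $L^2$ estimates for null forms.

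\medskip\noindent
\textbf{Keywords.} Chaplygin gases, Majda's conjecture, relativistic membrane, null form, bilinear estimate, global existence
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results and remarks}

Let $d\in\{2,3\}$. After normalizing the background density and sound speed to $1$, the motion of an isentropic Chaplygin gas in $\R^d$ is described by
\begin{equation}\label{Euler}
\left\{\begin{aligned}
&\p_t\rho+\Div(\rho v)=0,\\
&\p_t(\rho v)+\Div(\rho v\otimes v)+\nabla p=0,\qquad p=P_0-1/\rho,\\
&(\rho,v)(0,x)=(1+\rho_0(x),v_0(x)).
\end{aligned}\right.
\end{equation}
Every characteristic field of this system is linearly degenerate, so shocks are not expected. Majda's conjecture \cite[p.~89]{Majda}, in the form considered in \cite{GY}, is the following.

\medskip\noindent
\textbf{Conjecture.} Let $d=3$, $s>5/2$ and $(\rho_0,v_0)\in H^s$. Then the classical $H^s$ solution of \eqref{Euler} is global, unless $(\rho,v)$ itself becomes singular in finite time.

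\medskip
Gao and Yin \cite{GY} proved global existence for $d=3$ when $\rot v_0=0$ and
\begin{equation}\label{GYdata}
\|(\rho_0,v_0)\|_{H^N}+\sum_{|a|\le13}\|\w x^{1+\mu}\nabla^a(\rho_0,v_0)\|_{L^2}\le\ve\ll1,
\qquad N\ge15,\quad 0<\mu<\tfrac12 .
\end{equation}
Their bound for the $H^N$ norm is $C\ve(1+t)^{\mu/100}$. We remove the weight and the growth, reach the whole range of $s$ in the conjecture, and include the case $d=2$.

\begin{theorem}\label{thm:gas}
Let $d\in\{2,3\}$ and $s>d/2+1$. There are $\ve_0,C>0$, depending only on $d$ and $s$, with the following property. If $\rot v_0=0$ and $\|(\rho_0,v_0)\|_{H^s(\R^d)}\le\ve_0$, then \eqref{Euler} has a unique global solution with $(\rho-1,v)\in C(\R;H^s)\cap C^1(\R;H^{s-1})$. For all $t\in\R$, it satisfies $\rho\ge1/2$ and
\begin{equation}\label{uniform}
C^{-1}\|(\rho_0,v_0)\|_{H^s}\le\|(\rho-1,v)(t)\|_{H^s}\le C\|(\rho_0,v_0)\|_{H^s}.
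\end{equation}
\end{theorem}

\begin{remark}
The system is invariant under $(t,x)\mapsto(t/L,x/L)$. For global existence it is therefore enough that the scale invariant quantity $\|(\rho_0,v_0)\|_{L^2}^{1-d/(2s)}\|(\rho_0,v_0)\|_{\dot H^s}^{d/(2s)}$ be small.
\end{remark}

\begin{remark}
No pointwise decay rate can hold uniformly over the data in Theorem~\ref{thm:gas}. Indeed, by \eqref{uniform}, the state at time $-T$ of a fixed, sufficiently small solution is an admissible datum for every $T$. Under \eqref{GYdata}, the decay estimates of \cite{GY} apply to our solution by uniqueness.
\end{remark}

\begin{remark}
Theorem~\ref{thm:gas} does not settle the conjecture for flows with vorticity or for large data. We prove nothing about these two cases.
\end{remark}

We deduce Theorem~\ref{thm:gas} from a result on another equation. For an irrotational flow write $v=\nabla\phi$, where $\phi$ is normalized by Bernoulli's law
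\begin{equation}\label{Bernoulli}
\rho^{-2}=1+2\p_t\phi+|\nabla\phi|^2 .
\end{equation}
Take $t'=t+\phi(t,x)$ as a new time and set $u(t',x)=\phi(t,x)$. Then $u$ solves the relativistic membrane equation, which we write with the time again called $t$:
\begin{equation}\label{membrane}
\p_t\Big(\frac{\p_tu}{W}\Big)=\Div\Big(\frac{\nabla u}{W}\Big),\qquad W=\sqrt{1-(\p_tu)^2+|\nabla u|^2}.
\end{equation}
This correspondence goes back to Bordemann and Hoppe \cite{BH}. We verify it in Section~\ref{sec:gas}.

\begin{theorem}\label{thm:membrane}
Let $d\in\{2,3\}$ and $s>d/2+1$. If $\|\p u(0)\|_{H^s(\R^d)}$ is sufficiently small, then \eqref{membrane} has a unique global solution with $\p u\in C(\R;H^s)$, and $\sup_t\|\p u(t)\|_{H^s}\le C\|\p u(0)\|_{H^s}$. Moreover, there are solutions $u^\pm$ of the linear wave equation such that $\|\p u(t)-\p u^\pm(t)\|_{H^s}\to0$ as $t\to\pm\infty$.
\end{theorem}

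\subsection{Previous results}

\begin{itemize}
\item For small, smooth, localized irrotational data, global existence follows from the null condition. This is due to Christodoulou \cite{Ch} and Klainerman \cite{Kl} for $d=3$, and to Alinhac \cite{Al} for $d=2$. For \eqref{membrane}, see Lindblad \cite{Li}.

\item The closest work on \eqref{Euler} is \cite{GY}. The closest work on \eqref{membrane} is by Gao, Li and Yin \cite{GLY}, who treat general cubic systems in 3D. For unweighted data of size $\ve$ in $H^N$, $N\ge4$, they obtain the lifespan $e^{c\ve^{-2}}$ for \eqref{membrane}. With a weight $\w x^\mu$, $\mu>0$, they obtain global existence and scattering.

\item Zhang and Zhou \cite{ZZ} prove global existence for 3D quadratic null form equations with $\p u(0)\in H^{5/2+}$, assuming more than two angular derivatives. Wang and Zhou \cite{WZ} solve \eqref{membrane} globally for $d=2$ and small radial data in the critical space.

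\item Local well-posedness of \eqref{membrane} is known below $s=d/2+1$; see \cite{AIT,MR}. We do not consider that range.
\end{itemize}

Several ideas in our proof are borrowed. The joint bootstrap of energy and translated bilinear $L^2$ bounds through density--flux identities follows Ifrim and Tataru's work on cubic Schr\"odinger flows \cite{IT}; a related scheme is used in \cite{ZZ}. Frequency envelopes are due to Tao \cite{Tao}. Lemma~\ref{lem:divcurl} is the div--curl lemma of \cite{WZ}. Applying such an identity to integrals over hyperplanes is in the spirit of Planchon and Vega \cite{PV}, and Lemma~\ref{lem:ghost} is a planar form of Alinhac's ghost weight \cite{Al}. The pairing of plane waves with energy fluxes through null planes comes from Tataru \cite{Ta} and Klainerman and Rodnianski \cite{KR}.

\subsection{Sketch of the proof}

The usual energy estimate for a cubic equation needs an $L^2_tL^\infty_x$ bound. For $d\le3$ and $H^s$ data, such a bound fails even for free waves. We work instead with a first order unknown $U\approx\p u$ and with the vector $Q$ of all classical null forms. Our main estimate is
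\begin{equation}\label{sketch}
\|Q(U_\mu,U_\lambda)\|_{L^2_{t,x}}\ls\mu^{d/2}(\log2\mu)^{3/2}c_\mu c_\lambda,\qquad\mu\le\lambda,
\end{equation}
where $c_\lambda$ is the size of the data at frequency $\lambda$.

\smallskip\noindent
\textbf{Step 1.} The non-quadratic part of the Hamiltonian is a multiple of the \emph{square} of a null form. Hence every error in the frequency localized energy identity is a product of two null forms, each containing one of the two high frequency factors. In these errors, \eqref{sketch} takes over the role of Bernstein's inequality $\|U_\mu\|_{L^\infty}\ls\mu^{d/2}c_\mu$, and it also supplies the time integrability. This is why the classical condition $s>d/2+1$ suffices.

\smallskip\noindent
\textbf{Step 2.} We write $U_\mu$ as a superposition of flat plane waves and pair each of them with the flux of $U_\lambda$. As the equation is quasilinear, this loses a derivative. The loss is acceptable for interactions at angles $\ls1/\mu$.

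\smallskip\noindent
\textbf{Step 3.} For larger angles, we localize both waves in direction and apply the div--curl lemma to their energy densities. Summing over all angles gives \eqref{sketch}.

\smallskip\noindent
\textbf{Step 4.} To return to the gas, we compare Sobolev norms on the hypersurfaces $t=\text{const}$ and $t'=\text{const}$. For $d=2$ the potential need not be bounded, so these hypersurfaces can be arbitrarily far apart. The global energy identity of Step~1 handles this.

Section~\ref{sec:prelim} collects preliminaries, and Section~\ref{sec:boot} sets up the bootstrap. Steps 1--3 occupy Sections~\ref{sec:energy}--\ref{sec:bilinear}. The theorems are proved in Section~\ref{sec:proofs}.

\subsection{Notations}

\begin{itemize}
\item $\p=(\p_0,\dots,\p_d)=(\p_t,\nabla)$, $\w x=(1+|x|^2)^{1/2}$, $\hat\xi=\xi/|\xi|$, and $\tau_yf=f(\cdot-y)$ is translation in space.
\item Vectors in $\mathbb C^{1+d}$ are written $V=(V_0,\vec V)$, and $\w{\cdot,\cdot}$ is the Hermitian product. The dot product is bilinear.
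\item $\lambda,\mu,\nu\in\{1,2,4,\dots\}$. We use an inhomogeneous Littlewood--Paley decomposition $f=\sum f_\lambda$, $f_\lambda=\psi_\lambda(D)f$. The $\psi_\lambda$ are radial and supported in $\{\lambda/2\le|\xi|\le2\lambda\}$ for $\lambda\ge2$, and in $\{|\xi|\le2\}$ for $\lambda=1$.
\item In Sections~\ref{sec:boot}--\ref{sec:bilinear}, $L^p$ means $L^p([0,T]\times\R^d)$, and $L^\infty L^2$ means $L^\infty_tL^2_x$.
\item Constants in $\ls$ and $\sim$ depend only on $d$ and $s$. Constants in $\ls_A$ may also depend on the bootstrap constant $A$. No constant depends on $T$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Hamiltonian form and local theory}

Put $U=(\p_tu/W,\nabla u)$. Then $W^2=(1+|\vec U|^2)/(1+U_0^2)$, and \eqref{membrane} becomes
\begin{equation}\label{system}
\p_tU=J(\nabla)\mathcal H'(U),\qquad \rot\vec U=0,\qquad \mathcal H(U)=\sqrt{(1+U_0^2)(1+|\vec U|^2)} .
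\end{equation}
Here $\mathcal H'$ is the gradient of $\mathcal H$, and $J(\xi)=\sum\xi_jJ_j$ is the symmetric matrix given by $J(\xi)V=(\xi\cdot\vec V,\xi V_0)$. Let $q(X,V)=\vec X\cdot\vec V-X_0V_0$. Since $\mathcal H^2=(1+|U|^2/2)^2-q(U,U)^2/4$, we have
\begin{equation}\label{Phi}
\mathcal H=1+\tfrac12|U|^2+\Phi(U),\qquad\Phi(U)=\gamma(U)\,q(U,U)^2,
\end{equation}
with $\gamma$ analytic near $0$. We write $N=\Phi'(U)$ and $\mathcal K=\Phi''(U)$, so that $\p_tU=J(\nabla)(U+N)$.

Both \eqref{Euler} and \eqref{system} are symmetrizable hyperbolic systems; for \eqref{system} the symmetrizer is $\mathcal H''(U)$. We use the classical theory of such systems \cite{Kato,Majda}. For $s>d/2+1$, small $H^s$ data have a unique maximal solution in $C H^s\cap C^1H^{s-1}$. It depends continuously on the data on compact time intervals, and it can be continued as long as its $H^s$ norm stays small. Higher Sobolev regularity and the curl-free condition are propagated, and the speed of propagation is finite.

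\subsection{Null forms}

Let $(X\wedge V)_{\alpha\beta}=X_\alpha V_\beta-X_\beta V_\alpha$ and $Q(X,V)=(q(X,V),X\wedge V)$. Note that $|Q(X,V)|=|Q(V,X)|$. For $\omega\in\Sph$ put
\[
\ell_\omega=(-1,\omega),\qquad Z_\omega V=\vec V+\omega V_0 .
\]
Then $V=-V_0\ell_\omega+(0,Z_\omega V)$ and $Q(\ell_\omega,\ell_\omega)=0$. Therefore
\begin{equation}\label{good}
|Q(\ell_\omega,V)|\ls|Z_\omega V|,\qquad|Q(X,V)|\ls|X||Z_\omega V|+|Z_\omega X||V| .
\end{equation}
Expanding the square gives
\begin{equation}\label{fluxform}
\w{J(\omega)V,V}=|Z_\omega V|^2-|V|^2 .
\end{equation}

\begin{lemma}\label{lem:curl}
There are constant matrices $M_j$ such that $Q(X,J(\nabla)V)=\sum_jM_jQ(X,\p_jV)$ whenever $\rot\vec V=0$.
\end{lemma}

\begin{proof}
Let $\tilde V=J(\nabla)V=(\Div\vec V,\nabla V_0)$. Using $\p_jV_k=\p_kV_j$, we find
\begin{gather*}
q(X,\tilde V)=\sum_j(X\wedge\p_jV)_{j0},\qquad
(X\wedge\tilde V)_{jk}=(X\wedge\p_kV)_{j0}-(X\wedge\p_jV)_{k0},\\
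(X\wedge\tilde V)_{0j}=-q(X,\p_jV)+\sum_k(X\wedge\p_kV)_{kj}.\qedhere
\end{gather*}
\end{proof}

Expand $\Phi(U)=\sum_{k\ge4}\Phi_k(U^k)$, where $\Phi_k$ is a symmetric $k$-linear form and $U^k$ stands for $k$ copies of $U$. The next lemma says that any two arguments of $\Phi_k$ can be placed in two different null forms.

\begin{lemma}\label{lem:double}
We have
\[
\Phi_k(X_1,\dots,X_{k-2},V,\tilde V)=\sum_{i\ne j}\Lambda_{k,ij}\big(Q(X_i,V),\,Q(X_j,\tilde V),\,(X_l)_{l\ne i,j}\big),
\]
where the $\Lambda_{k,ij}$ are multilinear forms of norm at most $C^k$.
\end{lemma}

\begin{proof}
By \eqref{Phi}, $\Phi_k$ is an average of forms $\gamma_{k-4}(\cdots)\,q(\cdot,\cdot)\,q(\cdot,\cdot)$, where $\gamma_{k-4}$ is $(k-4)$-linear with norm at most $C^k$. Raising indices with $q$, we have the identities
\begin{align}
q(X,Y)\,V_\beta&=q(X,V)\,Y_\beta+X^\alpha(Y\wedge V)_{\alpha\beta},\label{id1}\\
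q(X,Y)\,q(V,\tilde V)&=q(X,\tilde V)\,q(Y,V)+\tfrac12(X\wedge V)_{\alpha\beta}(Y\wedge\tilde V)^{\alpha\beta}.\label{id2}
\end{align}
If $V$ and $\tilde V$ lie in different factors $q$, the term already has the required form. If they lie in the same factor $q$, use \eqref{id2}. In the remaining cases, each of $V,\tilde V$ that lies in $\gamma_{k-4}$ can be assigned its own factor $q(X_i,X_l)$, and we apply \eqref{id1} to it.
\end{proof}

\subsection{Frequency localization}

Let $0<\theta\le2$. A symbol $m$ is \emph{adapted to} $(\lambda,\theta,\omega)$ if it is supported where $|\xi|\sim\lambda$ and $|\hat\xi-\omega|\ls\theta$, and if
\[
|(\omega\cdot\nabla)^j\nabla_{\omega^\perp}^\alpha m|\ls_{j,\alpha}\lambda^{-j}(\lambda\theta)^{-|\alpha|}.
\]
The kernel $K$ of $m(D)$ then satisfies
\begin{equation}\label{kernel}
|K(y)|\ls\lambda^d\theta^{d-1}\big(1+\lambda|y\cdot\omega|+\lambda\theta|y|\big)^{-10}.
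\end{equation}
In particular, $\|K\|_{L^1}\ls1$, $\||y|K\|_{L^1}\ls(\lambda\theta)^{-1}$, and $|m(D)g|^2\ls|K|*|g|^2$. We also write
\[
R_\omega F(r)=\int_{x\cdot\omega=r}F\,dS,\qquad\varphi_\mu(r)=\mu\w{\mu r}^{-2}.
\]

For a real solution of \eqref{system}, define the scalar $z$ by $\hat z(\xi)=\frac12\ell_{\hat\xi}\cdot\hat U(\xi)$, and let $\ell(D)$ have the symbol $\ell_{\hat\xi}$. Since $\vec U$ is curl-free and $J(\hat\xi)\ell_{\hat\xi}=-\ell_{\hat\xi}$,
\begin{gather}
U=2\re\ell(D)z,\qquad\ell(D)z=\tfrac12\big(1+i|D|^{-1}J(\nabla)\big)U,\label{half}\\
(\p_t+i|\xi|)\hat z=-\tfrac i2|\xi|\,\ell_{\hat\xi}\cdot\hat N.\label{zeq}
\end{gather}

\subsection{A div--curl lemma}

\begin{lemma}\label{lem:divcurl}
Suppose that $(\p_t+\p_r)e_i=\p_rF_i+G_i$ on $[0,T]\times\R$ for $i=1,2$, where all functions are regular and integrable. Let $m_i=\sup_t\|e_i(t)\|_{L^1}$. Then
\[
\Big|\iint(e_1F_2-F_1e_2)\,dr\,dt\Big|\le2m_1m_2+m_1\|G_2\|_{L^1}+m_2\|G_1\|_{L^1}.
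\]
\end{lemma}

\begin{proof}
The functional $\iint_{r<r'}e_1(t,r)e_2(t,r')\,dr\,dr'$ is bounded by $m_1m_2$. Its time derivative is $\int(F_1e_2-e_1F_2)\,dr+\iint_{r<r'}\big(G_1(r)e_2(r')+e_1(r)G_2(r')\big)\,dr\,dr'$.
\end{proof}

\section{Bootstrap assumptions}\label{sec:boot}

Until the end of Section~\ref{sec:bilinear}, $U$ is a nonzero $H^\infty$ solution of \eqref{system} on $[0,T]$ with $\|U(0)\|_{H^s}\le\ve$. Fix $\beta$ with $d/2<\beta<s-1$, and define the frequency envelope
\[
c_\lambda=\sum_\nu\min\{(\nu/\lambda)^2,(\nu/\lambda)^{s+1}\}\,\|U_\nu(0)\|_{L^2_x}.
\]
Then $c_\nu\le\max\{(\lambda/\nu)^2,(\lambda/\nu)^{s+1}\}c_\lambda$. Since $s>2$, we also have
\begin{equation}\label{envelope}
\sum_\lambda\lambda^{2s}c_\lambda^2\sim\|U(0)\|_{H^s}^2,\qquad\sum_\lambda\lambda^{1+\beta}c_\lambda\ls\ve,\qquad\sum_{\nu\ge\lambda/k}\nu^jc_\nu\ls k^{s+1}\lambda^jc_\lambda
\end{equation}
for $j=0,1$ and $k\ge1$.

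We use three norms on $[0,T]\times\R^d$:
\begin{align*}
\|V\|_E&=\|V\|_{L^\infty L^2}+\sup_{\mu,\,y}\,(\mu^\beta c_\mu)^{-1}\|Q(\tau_yU_\mu,V)\|_{L^2},\\
\|X\|_Y&=\|X\|_{L^\infty}+\sup_{\|V\|_E\le1}\|Q(X,V)\|_{L^2},\\
\|G\|_*&=\|G\|_{L^2}+\|G\|_{L^\infty L^2}+\sup_{\|V\|_E\le1}\|G\cdot V\|_{L^1}.
\end{align*}
They are invariant under conjugation and under translations in space. Hence convolution with a scalar kernel $K$ has norm at most $\|K\|_{L^1}$ in each of them. By Lemma~\ref{lem:double},
\begin{equation}\label{multi}
\|\Phi_k(X_1,\dots,X_{k-2},V,\cdot)\|_*\le C^k\,\|V\|_E\prod_i\|X_i\|_Y .
\end{equation}
By Lemma~\ref{lem:curl}, if $\rot\vec V=0$, then
\begin{equation}\label{JV}
\|J(\nabla)V\|_E\ls\|\nabla V\|_E,\qquad\|J(\nabla)V\|_Y\ls\|\nabla V\|_Y .
\end{equation}

The bootstrap assumption, with a constant $A\ge2$, is
\begin{equation}\label{BA}
\|U_\lambda\|_E\le Ac_\lambda\quad\text{for all }\lambda .
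\end{equation}

\begin{proposition}\label{prop:main}
There is $C_0=C_0(d,s)\ge1$ such that, if \eqref{BA} holds and $\ve$ is small enough depending on $A$, then $\|U_\lambda\|_E\le C_0c_\lambda$ for all $\lambda$.
\end{proposition}

We assume \eqref{BA} and this smallness of $\ve$ until the proposition is proved. Bernstein's inequality and the definition of $E$ give $\|U_\mu\|_Y\ls_A\mu^\beta c_\mu$. Bernstein's inequality also gives
\begin{equation}\label{embed}
\|G\|_E\ls_A\|G\|_*,\qquad\|G_\lambda\|_Y\ls\lambda^{d/2}\|G_\lambda\|_* .
\end{equation}
Given $\lambda$ and $k$, we split
\[
U=\lo+\hi,\qquad\lo=\sum_{\nu\le\lambda/(4k)}U_\nu .
\]
Either $\lo=0$, or products of $k-1$ factors $\lo$ or $\p\lo$ have frequency less than $\lambda/2$. In both cases the Fourier transforms of these products vanish on the support of $\psi_\lambda$. By \eqref{envelope}, $\|\hi\|_E\ls_Ak^{s+1}c_\lambda$.

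\begin{lemma}\label{lem:basic}
We have
\[
\|N_\lambda\|_*\ls_A\ve^2c_\lambda,\qquad\|\p U_\lambda\|_E\ls_A\lambda c_\lambda,\qquad\sum_\nu\big(\|U_\nu\|_Y+\|\p U_\nu\|_Y\big)\ls_A\ve .
\]
\end{lemma}

\begin{proof}
We have $N=\sum_kk\,\Phi_k(U^{k-1},\cdot)$ and
\begin{equation}\label{telescope}
\psi_\lambda(D)\Phi_k(U^{k-1},\cdot)=\sum_{i=0}^{k-2}\psi_\lambda(D)\Phi_k\big(U^i,(\lo)^{k-2-i},\hi,\cdot\big).
\end{equation}
The $Y$ norms of $U$ and $\lo$ are at most $C_A\ve$. By \eqref{multi}, the $*$ norm of \eqref{telescope} is $\ls_A C^kk^{s+2}(C_A\ve)^{k-2}c_\lambda$. Summing over $k\ge4$ proves the first estimate.

The other two estimates are immediate for spatial derivatives. For the time derivative, use $\p_tU_\lambda=J(\nabla)U_\lambda+J(\nabla)N_\lambda$. Apply \eqref{JV} to the first term and \eqref{embed} to the second.
\end{proof}

All series in $k$ below converge in the same way. In particular,
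\begin{equation}\label{KV}
\|\mathcal KV\|_*+\|(\p_t\mathcal K)V\|_*\ls_A\ve^2\|V\|_E,\qquad\|\mathcal K\|_{L^\infty}\ls_A\ve^2 .
\end{equation}

\section{Energy estimate}\label{sec:energy}

Let $\lambda\ge2$ and $\lambda^{-1}\le\theta\le1$. A \emph{piece of type} $(\lambda,\theta)$ is a field
\[
B=\sum_{\alpha=0}^dm_\alpha(D)\p_\alpha U,
\]
where the symbols $\lambda m_\alpha$ are adapted to $(\lambda,\theta,\omega)$ for some $\omega$ and are supported in $\{\lambda/2\le|\xi|\le2\lambda\}$. For example, $U_\lambda$ is a piece of type $(\lambda,1)$. We also call $U_1$ a piece of type $(1,1)$.

\begin{lemma}[Density--flux identity]\label{lem:energy}
Let $B$ be a piece of type $(\lambda,\theta)$. There are a field $\tilde B=B+S$ and real functions $e,\mathcal G$ such that
\begin{gather}
\p_te=\sum_j\p_j\w{J_j\tilde B,\tilde B}+\mathcal G,\qquad\tfrac12|B|^2\le e\le2|B|^2,\label{df}\\
\|S\|_{L^2}^2+\big\||\tilde B|^2-e\big\|_{L^1}+\theta\|\mathcal G\|_{L^1}\le\ve c_\lambda^2.\label{dferr}
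\end{gather}
\end{lemma}

\begin{proof}
Let $S=\sum m_\alpha(D)\p_\alpha N$, or $S=N_1$ if $B=U_1$. Then $\p_tB=J(\nabla)\tilde B$. Set $\mathcal C=S-\mathcal KB$. We claim that
\begin{equation}\label{comm}
\|\mathcal C\|_*\ls_A\ve^2(\lambda\theta)^{-1}c_\lambda .
\end{equation}
For $B=U_1$ this follows from Lemma~\ref{lem:basic} and \eqref{KV}.

Otherwise we use $\p_\alpha N=\mathcal K\p_\alpha U$. Then $\mathcal C$ is the sum over $\alpha$ and $k$ of $k(k-1)$ times
\begin{align*}
&m(D)\Phi_k(U^{k-2},\p U,\cdot)-\Phi_k(U^{k-2},m(D)\p U,\cdot)\\
&\quad=m(D)\Phi_k(U^{k-2},\p\lo,\cdot)\\
&\qquad+\int K(y)\Big[\Phi_k\big((\tau_yU)^{k-2},\tau_y\p\hi,\cdot\big)-\Phi_k\big(U^{k-2},\tau_y\p\hi,\cdot\big)\Big]dy .
\end{align*}
Here $m=m_\alpha$, $\p=\p_\alpha$, and $K$ is the kernel of $m(D)$. Thus $\|K\|_{L^1}\ls\lambda^{-1}$ and $\||y|K\|_{L^1}\ls\lambda^{-2}\theta^{-1}$.

In the first term we may replace one factor $U$ by $\hi$, as in \eqref{telescope}. We measure that factor in $E$ and all the others in $Y$. This gives the bound $\ls_AC^k(C_A\ve)^{k-2}\lambda^{-1}c_\lambda$. In the second term we use
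\[
\|\tau_yU-U\|_Y\le|y|\,\|\nabla U\|_Y\ls_A\ve|y|,\qquad\|\p\hi\|_E\ls_Ak^{s+1}\lambda c_\lambda .
\]
This gives the bound $\ls_AC^k(C_A\ve)^{k-2}(\lambda\theta)^{-1}c_\lambda$. Summing over $k$ proves \eqref{comm}.

By Lemma~\ref{lem:basic}, $\|B\|_E\ls_Ac_\lambda$. Since $\lambda\theta\ge1$, \eqref{KV} and \eqref{comm} give $\|S\|_*\ls_A\ve^2c_\lambda$. The fields $B$ and $S$ have frequency at most $2\lambda$, and $\vec B$ is curl-free. So \eqref{JV} and \eqref{embed} give $\|\p_tB\|_E\ls_A\lambda c_\lambda$.

Now let $e=\w{B+\mathcal KB,B}$. Since $B+\mathcal KB=\tilde B-\mathcal C$, the identity in \eqref{df} holds with
\[
\mathcal G=\w{(\p_t\mathcal K)B,B}-2\re\w{\mathcal C,\p_tB}.
\]
Hence $\|\mathcal G\|_{L^1}\ls_A\ve^2\theta^{-1}c_\lambda^2$. Finally,
\[
|\tilde B|^2-e=2\re\w{S,B}+|S|^2-\w{\mathcal KB,B}
\]
has $L^1$ norm $\ls_A\ve^2c_\lambda^2$. Taking $\ve$ small in terms of $A$ completes the proof.
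\end{proof}

Integrating \eqref{df} for $B=U_\lambda$ gives
\begin{equation}\label{energy}
\|U_\lambda\|_{L^\infty L^2}\ls c_\lambda .
\end{equation}
We may also assume that $\|N_\lambda\|_*\le c_\lambda$. The constants in these two bounds and in \eqref{dferr} do not depend on $A$.

Let $\lambda\ge2$ and $\lambda^{-1}\le\theta\le1$. A \emph{packet of type} $(\lambda,\theta,\omega')$ is a field $b=m(D)\ell(D)z$, where $m$ is adapted to $(\lambda,\theta,\omega')$ and supported in $\{\lambda/2\le|\xi|\le2\lambda,\ |\hat\xi-\omega'|\le\theta\}$.

\begin{lemma}\label{lem:planes}
Let $b$ be a packet of type $(\lambda,\theta,\omega')$, or let $b=U_\lambda$ and $\theta=1$. There are functions $e\ge0$, $h\ge0$, $\mathcal G$ and $F_\omega$ such that, for every $\omega\in\Sph$,
\begin{gather}
(\p_t+\p_r)R_\omega e=\p_rR_\omega F_\omega+R_\omega\mathcal G,\label{plane1}\\
\tfrac14|b|^2-h\le e\le4|b|^2+h,\qquad\tfrac12|Z_\omega b|^2-h\le F_\omega\le2|Z_\omega b|^2+h,\label{plane2}\\
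\|b\|_{L^\infty L^2}^2+\|e\|_{L^\infty L^1}+\|h\|_{L^1}+\theta\|\mathcal G\|_{L^1}\ls c_\lambda^2.\label{plane3}
\end{gather}
\end{lemma}

\begin{proof}
If $b=U_\lambda$, take $B=b$. For a packet, take the piece $B=\frac12m(D)(U+i|D|^{-1}\p_tU)$. By \eqref{half}, $B-b=\frac i2m(D)|D|^{-1}J(\nabla)N$, which is $O(c_\lambda)$ in $L^2\cap L^\infty L^2$.

Integrate \eqref{df} over the hyperplanes $x\cdot\omega=r$ and use \eqref{fluxform}. This gives \eqref{plane1} with $F_\omega=|Z_\omega\tilde B|^2-(|\tilde B|^2-e)$. The other assertions hold with
\[
h=10\big(|B-b|^2+|S|^2+\big||\tilde B|^2-e\big|\big).\qedhere
\]
\end{proof}

\section{Plane wave estimates}\label{sec:planewave}

For a function $f(t,r)$, put
\[
\|f\|_{\mathcal P}=\|f(0)\|_{L^2_r}+\big\|((\p_t+\p_r)f)(t,r+t)\big\|_{L^2_rL^1_t}.
\]
This norm controls $\|f(t,r+t)\|_{L^2_rL^\infty_t}$. Therefore
\[
\sup_t\|f(t)\|_{L^2_r}^2+\|(\p_t+\p_r)|f|^2\|_{L^1}\ls\|f\|_{\mathcal P}^2 .
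\]

\begin{lemma}\label{lem:ghost}
Let $h$ be the function associated with $b=U_\lambda$ in Lemma~\ref{lem:planes}. For all $\omega$ and $y$,
\begin{equation}\label{ghost}
\|f(t,x\cdot\omega)\,Z_\omega\tau_yU_\lambda\|_{L^2}^2\ls\|f\|_{\mathcal P}^2\,c_\lambda^2+\int_0^T\|f(t)\|_{L^\infty_r}^2\|h(t)\|_{L^1_x}\,dt .
\end{equation}
Moreover,
\begin{equation}\label{flux}
\sup_{\omega,\,r}\int_0^T\big(R_\omega|Z_\omega U_\lambda|^2\big)(t,r+t)\,dt\ls\lambda c_\lambda^2 .
\end{equation}
\end{lemma}

\begin{proof}
Translating $f$, we may take $y=0$. Apply Lemma~\ref{lem:divcurl} to $(e_1,F_1)=(|f|^2,0)$ and to \eqref{plane1}, and use $|Z_\omega U_\lambda|^2\le2F_\omega+2h$. This gives \eqref{ghost}.

Next take $|f(t,r')|^2=\varphi_\lambda(r'-r-t)$ in \eqref{ghost}. Every $g$ of frequency at most $2\lambda$ satisfies $R_\omega|g|^2\ls\varphi_\lambda*R_\omega|g|^2$, and \eqref{flux} follows.
\end{proof}

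\begin{lemma}\label{lem:source}
For fixed $a\ge1$, let
\[
g^a_\omega(t,r)=\int_0^\infty e^{i\sigma r}\sigma^a\psi_\mu(\sigma\omega)\,\ell_\omega\cdot\hat N(t,\sigma\omega)\,d\sigma .
\]
Then $\|g^a_\omega(t,r+t)\|_{L^2_\omega L^2_rL^1_t}\ls\mu^{a-(d-1)/2}c_\mu$.
\end{lemma}

\begin{proof}
We have $g^a_\omega=K*R_\omega(\ell_\omega\cdot N)$, where $K$ is a kernel on $\R$ with $\|K\|_{L^1}\ls\mu^a$. This is true also for $\mu=1$, because the symbol is then in $H^1(\R)$.

Apply \eqref{telescope} at frequency $\mu$, and then Lemma~\ref{lem:double} with $V=\hi$ and $\tilde V=\ell_\omega$. Decompose the factor that is paired with $\ell_\omega$ into dyadic parts. This replaces $\ell_\omega\cdot N$ by a sum
\[
\sum_\nu G^{(\nu)}\cdot Q(U_\nu,\ell_\omega),\qquad\|G^{(\nu)}\|_{L^2}\ls_A\ve c_\mu,
\]
in which the $G^{(\nu)}$ do not depend on $\omega$.

Fix $\nu$ and write $G=G^{(\nu)}$. Let $G_\omega$ be the restriction of $G$ to the spatial frequencies within distance $2\nu$ of the segment $\{\sigma\omega:\sigma\ge0,\ \psi_\mu(\sigma\omega)\ne0\}$. Replacing $G$ by $G_\omega$ does not change $g^a_\omega$. A given frequency is retained only for a set of $\omega$ of measure $\ls(\nu/\mu)^{d-1}$. Hence
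\[
\int_{\Sph}\|G_\omega\|_{L^2}^2\,d\omega\ls(\nu/\mu)^{d-1}\|G\|_{L^2}^2 .
\]
By \eqref{good}, \eqref{flux} and the Cauchy--Schwarz inequality on each null plane $x\cdot\omega=r+t$,
\[
\big\|R_\omega\big(G_\omega\cdot Q(U_\nu,\ell_\omega)\big)(t,r+t)\big\|_{L^2_rL^1_t}\ls\nu^{1/2}c_\nu\|G_\omega\|_{L^2}.
\]
So the norm in the lemma is $\ls_A\mu^{a-(d-1)/2}\ve c_\mu\sum_\nu\nu^{d/2}c_\nu$. The last sum is $\ls\ve$, and the factor $\ve^2$ absorbs the dependence on $A$.
\end{proof}

Now define the plane wave profiles of $U_\mu$ by
\[
f_\omega(t,r)=(2\pi)^{-d}\int_0^\infty e^{i\sigma r}\,\widehat{z_\mu}(t,\sigma\omega)\,\sigma^{d-1}\,d\sigma .
\]
For a bounded function $\chi$ on $\Sph$, let $\chi(D)$ have the symbol $\chi(\hat\xi)$. Then
\begin{equation}\label{superpos}
\chi(D)\ell(D)z_\mu=\int_{\Sph}\chi(\omega)\,\ell_\omega\,f_\omega(t,x\cdot\omega)\,d\omega .
\end{equation}

\begin{lemma}\label{lem:near}
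For all $\mu,\lambda$, the function $\Gamma(\omega)=\sup_y\|f_\omega(t,x\cdot\omega)\,Z_\omega\tau_yU_\lambda\|_{L^2}^2$ satisfies
\[
\int_{\Sph}\Gamma(\omega)\,d\omega\ls\mu^{d+1}c_\mu^2c_\lambda^2 .
\]
\end{lemma}

\begin{proof}
For each $t$, Plancherel's theorem, Bernstein's inequality and \eqref{energy} give
\[
\int\|f_\omega(t)\|_{L^2_r}^2\,d\omega\ls\mu^{d-1}c_\mu^2,\qquad\int\|f_\omega(t)\|_{L^\infty_r}^2\,d\omega\ls\mu^dc_\mu^2 .
\]
By \eqref{zeq}, $(\p_t+\p_r)f_\omega$ is a constant multiple of $g_\omega^d$. So Lemma~\ref{lem:source} gives $\int\|f_\omega\|_{\mathcal P}^2\,d\omega\ls\mu^{d+1}c_\mu^2$. It remains to integrate \eqref{ghost} in $\omega$, noting that $h$ does not depend on $\omega$.
\end{proof}

\section{Bilinear estimates}\label{sec:bilinear}

\begin{lemma}[Separated packets]\label{lem:far}
There is a constant $C_*=C_*(d)\ge6$ with the following property. Let $2\le\mu\le\lambda$ and $\mu^{-1}\le\theta\le1$. Let $a$ and $b$ be packets of types $(\mu,\theta,\omega)$ and $(\lambda,\theta,\omega')$, with $\vartheta=|\omega-\omega'|\ge C_*\theta$. Then
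\[
\sup_y\big\||\tau_ya|\,|b|\big\|_{L^2}^2\ls\mu^d\theta^{d-1}\vartheta^{-2}c_\mu^2c_\lambda^2 .
\]
\end{lemma}

\begin{proof}
Translating $a$ only translates the functions in Lemma~\ref{lem:planes}, so we take $y=0$. Introduce the symmetric form
\[
[F,G]=\int_0^T\!\!\iint\varphi_\mu\big((x-x')\cdot\omega\big)F(t,x)G(t,x')\,dx\,dx'\,dt .
\]
It satisfies $|[F,G]|\le\mu\|F\|_{L^\infty L^1}\|G\|_{L^1}$. If $F\ge0$ and $m$ is adapted to $(\nu,\theta',\omega)$ with $\nu\ge\mu$, then
\begin{equation}\label{bracket}
[F,|m(D)g|^2]\ls[F,|g|^2].
\end{equation}
This follows from \eqref{kernel} and the inequality $\varphi_\mu(r+r')\ls\varphi_\mu(r)\w{\nu r'}^2$.

Write \eqref{plane1} for both $a$ and $b$, in the same direction $\omega$, and convolve the identity for $a$ with $\varphi_\mu$. Since $\theta^{-1}\le\mu$, Lemma~\ref{lem:divcurl} and \eqref{plane3} give
\[
[e^a,F^b_\omega]\le[F^a_\omega,e^b]+C\mu c_\mu^2c_\lambda^2 .
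\]
We insert \eqref{plane2} one factor at a time. Each resulting error pairs $h^a$ or $h^b$ with a function bounded in $L^\infty L^1$, and is therefore $O(\mu c_\mu^2c_\lambda^2)$. Hence
\begin{equation}\label{absorb}
[|a|^2,|Z_\omega b|^2]\le64\,[|Z_\omega a|^2,|b|^2]+C\mu c_\mu^2c_\lambda^2 .
\end{equation}

On the Fourier side, $Z_\omega a$ equals $-(\hat\xi-\omega)\widehat{a_0}$. On the Fourier support of $a$, the symbol $\hat\xi-\omega$ agrees with $\theta$ times a symbol adapted to $(\mu,\theta,\omega)$. Similarly,
\[
\hat b=\ell_{\hat\xi}\,\frac{\hat\xi-\omega}{|\hat\xi-\omega|^2}\cdot\widehat{Z_\omega b}.
\]
After a smooth cutoff to $|\xi|\sim\lambda$ and $|\hat\xi-\omega'|\le\vartheta/2$, this multiplier is $\vartheta^{-1}$ times a symbol adapted to $(\lambda,\vartheta,\omega)$. By \eqref{bracket},
\[
[|Z_\omega a|^2,|b|^2]\le C\theta^2[|a|^2,|b|^2],\qquad[|a|^2,|b|^2]\le C\vartheta^{-2}[|a|^2,|Z_\omega b|^2].
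\]
Here $C$ depends only on $d$, since only the Fourier supports of $a$ and $b$ were used. If $C_*$ is large, the first term on the right of \eqref{absorb} can be absorbed into the left side. We obtain
\[
[|a|^2,|b|^2]\ls\vartheta^{-2}\mu c_\mu^2c_\lambda^2 .
\]
Finally, \eqref{kernel} gives $|a(t,x)|^2\ls(\mu\theta)^{d-1}(\varphi_\mu*R_\omega|a|^2)(t,x\cdot\omega)$. Therefore $\||a||b|\|_{L^2}^2\ls(\mu\theta)^{d-1}[|a|^2,|b|^2]$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:bilinear}
For $\mu\le\lambda$,
\[
\sup_y\|Q(\tau_yU_\mu,U_\lambda)\|_{L^2}\ls\mu^{d/2}(\log2\mu)^{3/2}c_\mu c_\lambda .
\]
\end{lemma}

\begin{proof}
Lemmas~\ref{lem:near} and \ref{lem:far} are uniform in translations, so we omit $\tau_y$. For $\mu=1$, the result follows from \eqref{half}, \eqref{superpos}, \eqref{good} and Lemma~\ref{lem:near}.

Let $\mu\ge2$, $a=\ell(D)z_\mu$ and $b=\ell(D)z_\lambda$. By \eqref{half}, it is enough to bound $Q(a,b)$ and $Q(a,\bar b)$. The argument is the same for both.

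\smallskip\noindent
\emph{Angular decomposition.} For dyadic $\theta\in[\mu^{-1},1]$, let $\chi_{\theta,\omega}$ be a standard smooth partition of unity on $\Sph$. It is indexed by a maximal $\theta/2$-separated set of points $\omega$, and $\chi_{\theta,\omega}$ is supported in $|\hat\xi-\omega|\le\theta$. Put
\[
\Xi_\theta(\hat\xi,\hat\eta)=\sum_{|\omega-\omega'|\le C_*\theta}\chi_{\theta,\omega}(\hat\xi)\chi_{\theta,\omega'}(\hat\eta).
\]
Then $\Xi_1=1$, and $\Xi_{2\theta}=1$ on the support of $\Xi_\theta$. Therefore
\[
1=\Xi_{1/\mu}+\sum_{1/\mu\le\theta<1}\Xi_{2\theta}(1-\Xi_\theta).
\]
Each of these $O(\log2\mu)$ terms has a scale $\theta$ and can be written as $\sum_n\chi_n(\hat\xi)\chi_n'(\hat\eta)$ with the following properties.
\begin{itemize}
\item $a_n=\chi_n(D)a$ and $b_n=\chi_n'(D)b$ are packets of types $(\mu,\theta,\omega_n)$ and $(\lambda,\theta,\omega_n')$.
\item $|\omega_n-\omega_n'|\le3C_*\theta$, and every cap of radius $\theta$ contains $O(1)$ of the $\omega_n$, counted with multiplicity.
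\item $|\omega_n-\omega_n'|>C_*\theta$, except in the first term, where $\theta=1/\mu$.
\end{itemize}
Fix one term, and let $Q_n$ be $Q(a_n,b_n)$ or $Q(a_n,\bar b_n)$. It suffices to prove
\begin{equation}\label{goal}
\Big\|\sum_nQ_n\Big\|_{L^2}^2\ls\mu^d\log(2\mu)\,c_\mu^2c_\lambda^2 .
\end{equation}
On the Fourier supports of $a_n$ and $b_n$ we have $\hat\xi-\omega_n=O(\theta)$. So \eqref{good} with $\omega=\omega_n$ gives
\begin{equation}\label{gain}
|Q_n|\ls\theta\,a_n^*\,b_n^*,
\end{equation}
where $a_n^*$ and $b_n^*$ are sums of the moduli of $d+1$ packets of the same types as $a_n$ and $b_n$.

\smallskip\noindent
\emph{Diagonal part.} We claim that
\begin{equation}\label{diag}
\sum_n\|Q_n\|_{L^2}^2\ls\mu^dc_\mu^2c_\lambda^2 .
\end{equation}
If $|\omega_n-\omega_n'|>C_*\theta$, then \eqref{gain} and Lemma~\ref{lem:far} bound each summand by $C\mu^d\theta^{d-1}c_\mu^2c_\lambda^2$. There are $O(\theta^{1-d})$ summands, so \eqref{diag} holds.

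Now consider the first term, where $\theta=1/\mu$. By \eqref{half} and Lemma~\ref{lem:curl}, $Q(\ell_\omega,b_n)$ is the convolution of $Q(\ell_\omega,U_\lambda)$ with a matrix kernel of $L^1$ norm $O(1)$. Also $|Q(\ell_\omega,\bar b_n)|=|Q(\ell_\omega,b_n)|$. Hence \eqref{superpos} and the Cauchy--Schwarz inequality give
\[
\|Q_n\|_{L^2}^2\ls\theta^{d-1}\int_{|\omega-\omega_n|\le\theta}\Gamma(\omega)\,d\omega .
\]
By Lemma~\ref{lem:near}, the sum over $n$ is $\ls\mu^2c_\mu^2c_\lambda^2$. Since $d\ge2$, this proves \eqref{diag}.

\smallskip\noindent
\emph{Off-diagonal part.} Expand the square in \eqref{goal}. The pairs with $|\omega_n-\omega_{n'}|\le8C_*\theta$ are controlled by \eqref{diag}. For the other pairs we use \eqref{gain}, exchange partners, and apply Lemma~\ref{lem:far}:
\[
\|Q_nQ_{n'}\|_{L^1}\ls\theta^2\|a_n^*b_{n'}^*\|_{L^2}\|a_{n'}^*b_n^*\|_{L^2}\ls\mu^d\theta^{d-1}\frac{\theta^2}{|\omega_n-\omega_{n'}|^2}\,c_\mu^2c_\lambda^2 .
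\]
The sphere has dimension at most $2$. So, for fixed $n$, the sum of $\theta^2|\omega_n-\omega_{n'}|^{-2}$ over these $n'$ is $\ls\log(2/\theta)$. Summing over the $O(\theta^{1-d})$ values of $n$ proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Since $\beta>d/2$ and $|Q|$ is symmetric, Lemma~\ref{lem:bilinear} gives $\|Q(\tau_yU_\mu,U_\lambda)\|_{L^2}\ls\mu^\beta c_\mu c_\lambda$ for all $\mu$, $\lambda$ and $y$. Combine this with \eqref{energy}. Neither constant depends on $A$.
\end{proof}

\section{Proofs of Theorems \ref{thm:gas} and \ref{thm:membrane}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:membrane}}

By Moser's estimate, $\|U\|_{H^s}\sim\|\p u\|_{H^s}$ for small solutions. First let $U(0)\in H^\infty$ be nonzero, and take $A=2C_0$. Since $c_\lambda\ge\lambda^{-s-1}c_1$, the quantity $\sup_\lambda\|U_\lambda\|_E/c_\lambda$ is finite and continuous in $T$. It is at most $1$ at $T=0$. By Proposition~\ref{prop:main}, it stays below $C_0$. So $\|U(t)\|_{H^s}\ls\|U(0)\|_{H^s}$ by \eqref{envelope}, and the solution is global. All the preceding estimates now hold on $[0,\infty)$, and by time reversal on $(-\infty,0]$.

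Let $w_\mu=e^{it|D|}z_\mu$. We use \eqref{zeq}, Plancherel's theorem in polar coordinates, and Lemma~\ref{lem:source} with $a=(d+1)/2$. For every finite increasing sequence of times $t_n$, this gives
\begin{equation}\label{variation}
\sum_n\|w_\mu(t_{n+1})-w_\mu(t_n)\|_{L^2_x}^2\ls\big\|g_\omega^{(d+1)/2}(t,r+t)\big\|^2_{L^2_\omega L^2_rL^1_t}\ls\mu^2c_\mu^2 .
\end{equation}

For $U(0)\in H^s$, truncate the data in frequency. This does not increase the envelope. By continuous dependence, \eqref{energy} and \eqref{variation} hold for the $H^s$ solution on its interval of existence. That solution is therefore global and obeys the stated bound.

By \eqref{variation}, each $w_\mu(t)$ converges in $L^2$ as $t\to\pm\infty$. By \eqref{energy} and dominated convergence, $e^{it|D|}z(t)$ converges in $H^s$. Hence $U-\p u^\pm\to0$ in $H^s$ for some free waves $u^\pm$. In particular $\|U(t)\|_{L^\infty}\to0$, and so $\|\p u-U\|_{H^s}\ls\|U\|_{L^\infty}^2\|U\|_{H^s}\to0$. \qed

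\subsection{Traces on spacelike hypersurfaces}

The next lemma places no bound on the size of $\zeta$ itself.

\begin{lemma}\label{lem:trace}
There is $\delta=\delta(d,s)>0$ with the following property. Let $U$ be the global solution of \eqref{system} with $U(0)\in C_0^\infty$ and $\|U(0)\|_{H^s}\le\delta$. Let $\zeta$ be smooth and constant outside a compact set, with $\|\nabla\zeta\|_{H^s}\le\delta$. Then
\[
\|U(\zeta(\cdot),\cdot)\|_{H^s}\sim\|U(0)\|_{H^s}.
\]
\end{lemma}

\begin{proof}
Put $\mathcal I=\|U(0)\|_{H^s}^2$ and $V_T(x)=U(T+\zeta(x),x)$. The implicit constants below do not depend on $\delta$.

\smallskip\noindent
\emph{Step 1: an averaged estimate.} Fix $T_0\in\R$ and let $\varphi(T)=\pi^{-1}\w{T-T_0}^{-2}$. Multiply \eqref{df} for $B=U_\lambda$ by $\int_{t-\zeta(x)}^\infty\varphi$, and integrate over $\R^{1+d}$. This weight tends uniformly to $1$ as $t\to-\infty$ and to $0$ as $t\to+\infty$. Using \eqref{dferr}, we get
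\[
\iint\varphi(t-\zeta(x))\Big(e+\sum_j\p_j\zeta\,\w{J_j\tilde B,\tilde B}\Big)dx\,dt=\int e(0,x)\,dx+O(\delta c_\lambda^2).
\]
We have $|\nabla\zeta|\ls\delta$, and $|\tilde B|^2-e$ is $O(\delta c_\lambda^2)$ in $L^1$. Multiplying by $\lambda^{2s}$ and summing therefore gives
\begin{equation}\label{avg}
\sum_\lambda\lambda^{2s}\iint\varphi(t-\zeta(x))|U_\lambda|^2\,dx\,dt\sim\mathcal I .
\end{equation}

\smallskip\noindent
\emph{Step 2: moving the hypersurface.} Let $\zeta_\sigma=\zeta^0+\sigma\zeta^1$ and $V^\sigma(x)=U(\zeta_\sigma(x),x)$. With $A_j=J_j\mathcal H''$, the chain rule gives
\begin{equation}\label{tilt}
\Big(1+\sum_j\p_j\zeta_\sigma\,A_j(V^\sigma)\Big)\p_\sigma V^\sigma=\zeta^1\sum_jA_j(V^\sigma)\,\p_jV^\sigma .
\end{equation}
After multiplication by $\mathcal H''(V^\sigma)$, this is a symmetric hyperbolic system. We use it in two cases.

(a) Let $\zeta^0=\zeta$ and $\zeta^1=1$, so that $V^\sigma=V_\sigma$. Write the system as $\p_\sigma V=\sum\mathcal A_j\p_jV$. By Theorem~\ref{thm:membrane}, $\|V\|_{W^{1,\infty}}\ls\delta$. Hence the first derivatives of the symmetrizer and of $\mathcal A_j$ are $O(\delta)$. The commutator term in the standard $H^s$ energy estimate is bounded by a constant times
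\[
\|\nabla\mathcal A\|_{L^\infty}\|V\|_{H^s}+\|\nabla\mathcal A\|_{H^{s-1}}\|\nabla V\|_{L^\infty}\ls\delta\|V\|_{H^s}.
\]
Here we used $\|\nabla\mathcal A\|_{H^{s-1}}\ls\|V\|_{H^s}+\delta$ and $\|\nabla V\|_{L^\infty}\ls\min\{\delta,\|V\|_{H^s}\}$. By Gronwall's inequality,
\begin{equation}\label{slow}
\|V_T\|_{H^s}\sim\|V_{T'}\|_{H^s}\qquad\text{for }|T-T'|\le1/\delta .
\end{equation}

(b) For $n\in\mathbb Z^d$, let $\zeta^0=T+\zeta(n)$ and $\zeta^1=\chi(x-n)(\zeta(x)-\zeta(n))$, where $\chi\in C_0^\infty$ equals $1$ on $\{|x|\le2\}$. Then $\|\zeta^1\|_{H^{s+1}}\ls\delta$. The same energy estimate gives $\|V^\sigma\|_{H^s}\ls\delta$ for $0\le\sigma\le1$.

We may thus regard \eqref{tilt} as a linear symmetric hyperbolic system with $H^s$ coefficients and propagation speed $O(\delta)$. Let $\|\cdot\|_{n,R}$ be the $H^s$ restriction norm on the ball $|x-n|<R$. Solve the linear system with extended data, starting from $\sigma=0$ or from $\sigma=1$. Finite speed of propagation gives
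\[
\|V_T\|_{n,1}\ls\|U(T+\zeta(n))\|_{n,2},\qquad\|U(T+\zeta(n))\|_{n,1}\ls\|V_T\|_{n,2}.
\]

\smallskip\noindent
\emph{Step 3: conclusion.} Square the last two inequalities, sum in $n$, and integrate against $\varphi(T)\,dT$. In the terms containing $U$, substitute $t=T+\zeta(n)$. Now apply Lemma~\ref{lem:local}, with the weight $1$ to $V_T$ and with the weight $\varphi(t-\zeta(\cdot))$ to $U(t)$. By \eqref{avg},
\[
\int\w{T-T_0}^{-2}\|V_T\|_{H^s}^2\,dT\sim\mathcal I\qquad\text{for every }T_0 .
\]
Together with \eqref{slow}, this gives $\sup_T\|V_T\|_{H^s}^2\ls\mathcal I$. Taking $T_0=0$ and splitting the integral at $|T|=1/\delta$ then gives $\mathcal I\ls\|V_0\|_{H^s}^2+\delta\,\mathcal I$. For small $\delta$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gas}}\label{sec:gas}

\emph{The change of variables.} Let $\phi$ be smooth with $|\p\phi|$ small. Define $v=\nabla\phi$, and define $\rho$ by \eqref{Bernoulli}, so that
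\[
\eta:=\p_t\phi=\tfrac12(\rho^{-2}-1-|v|^2).
\]
The gradient of this relation is the velocity equation. Thus \eqref{Euler} reduces to the conservation of mass.

In the variables $(t',x)$, $t'=t+\phi$, the time derivative is $(1+\eta)^{-1}\p_t$ and the spatial gradient is $\nabla-(1+\eta)^{-1}v\,\p_t$. For $u(t',x)=\phi(t,x)$ we find $W^{-1}=\rho(1+\eta)$, $\nabla u/W=\rho v$, and
\[
U(t+\phi(t,x),x)=\Psi(\rho,v)(t,x),\qquad\Psi(\rho,v)=\Big(\rho\eta,\frac v{1+\eta}\Big).
\]
The map $\Psi$ is a local diffeomorphism with $\Psi(1,0)=0$. Take the left side of \eqref{membrane} minus its right side, and multiply by $1+\eta$. Since $\p_t\eta=-\rho^{-3}\p_t\rho-v\cdot\p_tv$, the result is
\[
\p_t(\rho\eta)+v\cdot\p_t(\rho v)-(1+\eta)\Div(\rho v)=-(1+\eta)\big(\p_t\rho+\Div(\rho v)\big).
\]
So \eqref{Euler} for $\phi$ is equivalent to \eqref{membrane} for $u$.

Let $U$ be as in Lemma~\ref{lem:trace}, with $u(0)\in C_0^\infty$. The map $(t',x)\mapsto(t'-u,x)$ is a diffeomorphism of $\R^{1+d}$, so $u$ defines a global smooth flow $(\rho,v)$. The time slice $t$ of this flow is the hypersurface $t'=\zeta(x)=t+\phi(t,x)$, and $\nabla\zeta=v(t)$. By Lemma~\ref{lem:trace} and Moser's estimate, there is $C_1\ge1$ such that
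\begin{equation}\label{compare}
\|(\rho-1,v)(t)\|_{H^s}\le\delta\quad\Longrightarrow\quad C_1^{-1}\|U(0)\|_{H^s}\le\|(\rho-1,v)(t)\|_{H^s}\le C_1\|U(0)\|_{H^s}.
\end{equation}

\smallskip\noindent
\emph{Smooth compactly supported data.} Let $\rho_0,\phi_0\in C_0^\infty$ and $v_0=\nabla\phi_0$. Suppose that $\ve=\|(\rho_0,v_0)\|_{H^s}$ satisfies $C_1^2\ve\le\delta/2$. Put $M=2\|\phi_0\|_{L^\infty}+2$.

For $\kappa\in[0,1]$, consider the flow with $\rho(0)=1+\kappa\rho_0$ and $\phi(0)=\kappa\phi_0$. Suppose that it exists on $[-M,M]$ with $\|(\rho-1,v)(t)\|_{H^s}\le\delta$. Then $|\p_t\phi|\le1/2$. So the slab $|t|<M$ contains all the hypersurfaces $t'=\sigma\kappa\phi_0(x)$, $0\le\sigma\le1$. In particular, the flow defines data $U^\kappa(0)\in C_0^\infty$ on $t'=0$. Let $\Theta$ be the set of $\kappa$ for which the flow has these properties and, in addition, $\|U^\kappa(0)\|_{H^s}\le\delta$. Clearly $0\in\Theta$.

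Let $\kappa\in\Theta$. Theorem~\ref{thm:membrane} gives a global solution with the data $U^\kappa(0)$. By uniqueness for \eqref{tilt}, it agrees with the transformed flow on the hypersurfaces just mentioned. One of these is $t=0$. So the associated global flow has the prescribed data, and it extends the given flow.

By \eqref{compare} at $t=0$, $\|U^\kappa(0)\|_{H^s}\le C_1\ve\le\delta/2$. By \eqref{compare} and continuity in $t$, we then have $\|(\rho-1,v)(t)\|_{H^s}\le C_1^2\ve\le\delta/2$ for all $t$.

On $[-M,M]$ the flow depends continuously on $\kappa$ in every Sobolev space. By the implicit function theorem, so does $U^\kappa(0)$. The improved bounds and the continuation criterion therefore show that $\Theta$ is both open and closed in $[0,1]$. Hence $1\in\Theta$, and \eqref{compare} gives \eqref{uniform} with $C=C_1^2$.

\smallskip\noindent
\emph{General data.} The fields $\nabla\phi_0$ with $\phi_0\in C_0^\infty$ are dense among the curl-free fields in $H^s$. To see this, first cut off the low and high frequencies, and then truncate the potential. Take $\ve_0=\delta/(4C_1^2)$ and approximate the given data in this way. By continuous dependence, \eqref{uniform} holds on the maximal interval of existence of the $H^s$ solution. That interval is therefore $\R$. The bound $\rho\ge1/2$ follows from Sobolev embedding. \qed

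\appendix
\section{A technical lemma}

\begin{lemma}\label{lem:local}
Let $w>0$ satisfy $w(x)\ls w(y)\w{x-y}^2$ for all $x,y\in\R^d$. For $R=1,2$,
\[
\sum_{n\in\mathbb Z^d}w(n)\|f\|_{n,R}^2\sim\sum_\lambda\lambda^{2s}\int w|f_\lambda|^2\,dx .
\]
\end{lemma}

\begin{proof}
Let $\chi\in C_0^\infty$, $\chi_n=\chi(\cdot-n)$, and let $m>s$ be an integer. The standard estimate for sums of smooth pieces, together with the decay of the Littlewood--Paley kernels, gives
\[
\|\chi_nf\|_{H^s}^2\ls\sum_\lambda\big(\lambda^{2s}\|\chi_nf_\lambda\|_{L^2}^2+\lambda^{2s-2m}\|\chi_nf_\lambda\|_{H^m}^2\big)\ls\sum_\lambda\lambda^{2s}\int\w{x-n}^{-10}|f_\lambda|^2\,dx .
\]
Multiplying by $w(n)$ and summing proves $\ls$.

For the converse, choose $\chi$ supported in the unit ball with $\sum_n\chi_n=1$. This is possible because $d\le3$. The decay of the kernels gives
\[
\sum_\lambda\lambda^{2s}\|(\chi_nf)_\lambda\|_{L^2(|x-n'|<1)}^2\ls\w{n-n'}^{-20}\|f\|_{n,1}^2 .
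\]
Sum over $n$ by the Cauchy--Schwarz inequality, and then over $n'$ with the weights $w(n')$.
\end{proof}

\end{document}
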